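\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,multicol}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{label=(\roman*)}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\A}{\mathbf{A}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\rG}{\mathrm{G}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rZ}{\mathrm{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\gb}{\mathfrak{b}}
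\newcommand{\gm}{\mathfrak{m}}
\newcommand{\gn}{\mathfrak{n}}
\newcommand{\gt}{\mathfrak{t}}
\newcommand{\gy}{\mathfrak{y}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Harbater's conjecture over dihedral fields]{Harbater's conjecture over dihedral fields and unipotent Taylor--Wiles primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Harbater conjectured that the Galois group of a tame extension of $\Q$ unramified outside $n$ can be generated by $\log n+C$ elements. We prove this for $2$-extensions of generalized dihedral fields, real or imaginary, and for nilpotent extensions of ring class fields of imaginary quadratic fields having at least two ramified primes. The proof compares a Galois cohomology group with the multiplicity of an eigensystem in a space of Katz modular forms. In characteristic $2$ the usual Taylor--Wiles primes do not detect this group, and we replace them by primes with unipotent Frobenius. We give applications to class field towers and to $2$-torsion in class groups.
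\end{abstract}
\maketitle

\section*{Introduction}

By a theorem of Grothendieck, the tame fundamental group of a curve of genus $g$ with $r$ punctures over an algebraically closed field is topologically generated by $2g+r$ elements. Shafarevich \cite{Sha} asked whether Galois groups of number fields with restricted ramification are likewise finitely generated. The question is still open, although it has recently been studied for the random groups which model them \cite{PS,SZ}. Writing $d(G)$ for the minimal number of generators of a group $G$, Harbater \cite{Har} proposed a quantitative answer in the tame case: there should be an absolute constant $C$ such that
\begin{equation}\label{eq:harbater}
d(\Gal(L/\Q))\leqslant \log n+C
\end{equation}
for every finite tamely ramified Galois extension $L/\Q$, where $n$ is the product of the ramified primes.

For nilpotent groups \eqref{eq:harbater} follows from class field theory, and Pollak \cite{Pol} proved it for groups having a nilpotent subgroup of index $2$ or $3$. The difficulty in going further comes from chief factors of small dimension on which the group acts through a large quotient. Class number estimates bound the number of such factors only in terms of the order of that quotient, which can be as large as a power of $n$. In this paper we treat the case where the quotient is dihedral, of arbitrary order.

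Let $K$ be a quadratic field. We say that a finite abelian extension $H$ of $K$ is \emph{generalized dihedral} if it is Galois over $\Q$ and $\Gal(K/\Q)$ acts on $\Gal(H/K)$ by inversion. The Hilbert class field of $K$ and its ring class fields are examples. We say that a prime $p$ is \emph{admissible} for $K$ if
\[
K\not\subset\Q(\zeta_{p^\infty}),\quad\text{and either $p=2$ or $K$ is imaginary.}
\]
If $K$ is imaginary and ramified at two primes or more, then all primes are admissible. The prime $2$ is admissible for every $K$ not contained in $\Q(\zeta_8)$, in particular for every tamely ramified $K$.

\begin{theoremletter}\label{thm:A}
Let $L/\Q$ be a finite Galois extension and let $n$ be the product of its ramified primes. Assume that $L$ contains a tamely ramified generalized dihedral extension $H$ of a quadratic field $K$, that $\Gal(L/H)$ is nilpotent, and that all the primes dividing $[L:H]$ are admissible for $K$. Then for every $\varepsilon>0$
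\[
d(\Gal(L/\Q))\leqslant \frac{1+\varepsilon}{\log 4}\,\log n+C_\varepsilon,
\]
where $C_\varepsilon$ depends only on $\varepsilon$. In particular, Harbater's inequality \eqref{eq:harbater} holds for all such $L$.
\end{theoremletter}

No bound is imposed on $[H:K]$. Multiquadratic fields show that the order of magnitude is optimal up to a factor $\log\log n$. The theorem leaves the general conjecture open, and even over dihedral fields it omits odd $p$ when $K$ is real, as well as the prime $p$ when $K=\Q(\sqrt{-p})$ (see Remark~\ref{rem:limits}).

An argument of Gasch\"utz reduces Theorem~\ref{thm:A} to a bound for the cohomology of a character of $K$, which has to be uniform in the characteristic. Set $\kappa_p=2$ for $p$ odd and $\kappa_2=3$.

\begin{theoremletter}\label{thm:B}
Let $p$ be admissible for $K$ and let $\psi:\rG_K\to\overline{\F}_p^\times$ be a tamely ramified character such that $\psi^c=\psi^{-1}\neq\psi$. Let $n_\psi$ be the product of the primes at which $\Ind_K^\Q\psi$ ramifies, and let $S$ be a finite set of primes containing those dividing $6pn_\psi$. Then for every $\varepsilon>0$
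\[
\dim \rH^1(\rG_{K,S},\psi)\leqslant \frac{1+\varepsilon}{\log\kappa_p}\,\log n_\psi+C_\varepsilon\cdot\#S,
\]
where $C_\varepsilon$ depends only on $\varepsilon$.
\end{theoremletter}

We now outline the proof. The representation $\Ind_K^\Q\psi$ is a summand of the adjoint of a modular dihedral representation $\bar\rho$. We show that the multiplicity of $\bar\rho$ in a space of modular forms is exponential in $\dim\rH^1(\rG_{K,S},\psi)$, while the whole space can be chosen of dimension about $n_\psi$. Following Wiles and Taylor \cite{Wil,TW}, we add $q$ auxiliary primes to the level, at which no first order deformation of $\bar\rho$ can ramify in the direction of $\psi$. For $p$ odd, the diamond operators then provide $q$ parameters lying in the square of the maximal ideal of the Hecke algebra, and a count of Golod--Shafarevich type yields a multiplicity of about $2^q$. Uniformity in $p$ forces us to use weight one, where freeness over the diamond operators is replaced by a balanced presentation, as in the work of Calegari and Geraghty \cite{CG}. We do not identify the Hecke algebra with a deformation ring. In this respect the argument is related to that of Khare and Patrikis \cite{KP}, who bound the order of adjoint Selmer groups in terms of congruence modules.

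For $p=2$ a new argument is needed. Let $u_v$ and $u_v'$ be the two Frobenius eigenvalues at an auxiliary prime $v$. A prime can detect the cohomology of $\psi$ only if these are residually equal, which is precisely what the Taylor--Wiles method forbids. This obstacle is familiar from modularity lifting, where Allen \cite{All} got around it by the method of Skinner and Wiles, excluding imaginary $K$ in which $2$ splits (see also \cite{OAI}). We work directly with primes whose Frobenius is projectively unipotent and non-trivial. At such a prime the diamond parameter factors as
\[
t_v=b_v\cdot(u_v'-u_v),
\]
where $b_v$ measures the ramification. We have no bound for the length of the quotient by the $t_v$, since it includes forms which are new at $v$. However, a lemma of Lech \cite{Lech} and an identity in the Iwahori--Hecke algebra show that the quotient by the $b_v$ embeds in the space of old forms. This is a quantitative form of Mazur's principle (cf.~\cite{Rib}), and it costs a factor $2^q$. The loss is more than recovered, because modulo a few elements the $b_v$ lie in the \emph{sixth} power of the maximal ideal. As all representations are odd in characteristic $2$, this argument applies to totally real dihedral fields as well.

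We end with two applications.

\subsubsection*{The second Hilbert class field}
Let $K$ be an imaginary quadratic field of discriminant $D$ and even class number, and let $K^{(2)}$ be its maximal unramified metabelian extension. Class number estimates give $d(\Gal(K^{(2)}/K))\leqslant|D|^{1/2+o(1)}$. We show in Corollary~\ref{cor:tower} that $(1+o(1))\log_2|D|$ generators suffice, in keeping with the analogy between $\log|D|$ and the genus of a curve.

\subsubsection*{The $2$-torsion in the class group of a Hilbert class field}
For number fields $E$ of fixed degree $g$, Bhargava, Shankar, Taniguchi, Thorne, Tsimerman and Zhao \cite{BSTTTZ} proved that $\#\Cl_E[2]\ll|D_E|^{1/2-1/(2g)+\varepsilon}$. The saving tends to zero as $g$ grows. In Corollary~\ref{cor:torsion} we obtain the exponent $0.316$ for the Hilbert class fields of imaginary quadratic fields of prime discriminant, whose degrees tend to infinity.

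\tableofcontents

\subsection*{General notation}
Given a number field $E$, we let $\rG_E$ be its absolute Galois group, $D_E$ its discriminant and $\Cl_E$ its class group. For a finite set $S$ of rational primes, $\rG_{E,S}$ is the Galois group of the maximal extension of $E$ unramified outside the places above $S$ and $\infty$. Frobenius elements are arithmetic. The conjugate of a character $\phi$ of $\rG_K$ by an element of $\rG_\Q\setminus\rG_K$ is denoted by $\phi^c$.

We set $k=\overline{\F}_p$ and let $\chi_p$ be the mod $p$ cyclotomic character. Unless stated otherwise, dimensions and duals are taken over $k$. All local $k$-algebras, and all modules over them, are finite-dimensional. In \S\S\ref{sec:galois}--\ref{sec:mult} we fix $K$, $p$, $\psi$ and $S$ as in Theorem~\ref{thm:B}.

\section{Lengths of modules over local rings}\label{sec:algebra}

This section contains the commutative algebra which takes the place of a patching argument.

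\subsection{Growth of Hilbert functions}

\begin{lemma}\label{lem:hilbert}
Let $d\leqslant q$, $e$ and $\mu$ be positive integers and let $c>0$. Assume that for infinitely many $J$ there exist a local $k$-algebra $(A,\gn)$, an $A$-module $M$ and an ideal $\gb\subset\gn^e$ generated by $q$ elements, such that
\[
\dim M/\gb M\leqslant\mu\quad\text{and}\quad\dim M/\gb^JM\geqslant cJ^d.
\]
Then $\mu\geqslant(e\lambda)^d(1+\lambda)^{-q}$ for every integer $\lambda\geqslant1$.
\end{lemma}

\begin{proof}
The module $\gb^iM/\gb^{i+1}M$ is a quotient of the sum of $\binom{i+q-1}{i}$ copies of $M/\gb M$. Hence for all $j\geqslant 1$
\begin{equation}\label{eq:upper}
\dim M/\gn^{ej}M\leqslant\dim M/\gb^jM\leqslant\mu\binom{j+q-1}{q}.
\end{equation}
Moreover $\gn^\mu M\subset\gb M$, so that
\begin{equation}\label{eq:lower}
\dim M/\gn^{\mu J}M\geqslant cJ^d.
\end{equation}

Fix $i\geqslant1$. We claim that $\dim\gn^iM/\gn^{i+1}M\geqslant\binom{i+d-1}{i}$ as soon as $J$ is large. Suppose that this inequality fails. The graded module $\bigoplus_u\gn^uM/\gn^{u+1}M$ is a sum of at most $\mu$ cyclic submodules generated in degree $0$, each of which is isomorphic to a graded quotient of a polynomial ring. Write the dimension in degree $i$ of one of them as $\sum_{s=1}^i\binom{a_s}{s}$ with $a_i>\dots>a_1\geqslant0$. Then $a_i\leqslant i+d-2$, hence $a_s\leqslant s+d-2$ for all $s$. By Macaulay's theorem \cite[Thm.~4.2.10]{BH}, its dimension in any degree $u\geqslant i$ is at most
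\[
\sum_{s=1}^i\binom{a_s+u-i}{s+u-i}\leqslant i\binom{u+d-2}{u}.
\]
Since \eqref{eq:upper} bounds $\dim M/\gn^iM$ independently of $J$, we get $\dim M/\gn^{\mu J}M=O(J^{d-1})$, with a constant depending only on $i,d,q$ and $\mu$. This contradicts \eqref{eq:lower} for large $J$ and proves the claim.

Take $j=\lambda d$ and apply the claim to all $1\leqslant i<ej$. As $M\neq0$, we find $\dim M/\gn^{ej}M\geqslant\binom{ej+d-1}{d}$ for large $J$. Now \eqref{eq:upper} gives
\[
\mu\geqslant\prod_{u=0}^{d-1}\frac{ej+u}{j+u}\cdot\prod_{u=d+1}^{q}\frac{u}{j+u-1}\geqslant\Big(\frac{e\lambda}{1+\lambda}\Big)^d(1+\lambda)^{d-q}.\qedhere
\]
\end{proof}

\subsection{Modules over the diamond operators}
For $q,N\geqslant1$ we set
\[
\Lambda=k[t_1,\dots,t_q]/(t_1^{p^N},\dots,t_q^{p^N}),\qquad\gt=(t_1,\dots,t_q).
\]

\begin{lemma}\label{lem:balanced}
Let $M\neq0$ be a $\Lambda$-module having a presentation with no more relations than generators. Then $\dim M/\gt^JM\geqslant J^{q-1}/(q-1)!$ for all $1\leqslant J\leqslant p^N$.
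\end{lemma}

\begin{proof}
After removing redundant generators and adding zero relations, $M$ is the cokernel of a square matrix of size $g\geqslant1$ with entries in $\gt$. The image of this matrix in $(\Lambda/\gt^J)^g$ is a quotient of $(\Lambda/\gt^{J-1})^g$. Hence $\dim M/\gt^JM\geqslant g\dim\gt^{J-1}/\gt^J=g\binom{J+q-2}{q-1}$.
\end{proof}

The next lemma is a variant for modules of Lech's results on independent elements \cite{Lech}.

\begin{lemma}\label{lem:lech}
Let $A$ be a commutative $\Lambda$-algebra and let $M$ be an $A$-module which is free of finite rank over $\Lambda$. Assume that $t_i=b_i\delta_i$ in $A$ for all $i$, and set $\gb=(b_1,\dots,b_q)$.
\begin{enumerate}
\item Multiplication by $\delta_1\cdots\delta_q$ induces an injection $M/\gb M\hookrightarrow M/\gt M$.
\item If $2\leqslant 2j\leqslant p^N$, then $\dim M/(b_1^j,\dots,b_q^j)M=j^q\dim M/\gb M$.
\end{enumerate}
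\end{lemma}

\begin{proof}
Call a sequence $(x_1,\dots,x_q)$ in $A$ \emph{independent} if $\sum x_im_i=0$ with $m_i\in M$ implies that all the $m_i$ lie in $(x_1,\dots,x_q)M$. Write $x'=(x_2,\dots,x_q)$ and assume that $(yz,x')$ is independent. We claim that $(y,x')$ is independent, and that the sequence
\begin{equation}\label{eq:lech}
0\to M/(z,x')M\xrightarrow{\ y\ }M/(yz,x')M\to M/(y,x')M\to0
\end{equation}
is exact. Let $ym_1+\sum_{i\geqslant2}x_im_i=0$. Multiplying by $z$, we see that $m_1=yzn_1+\sum_{i\geqslant2}x_in_i$ for some $n_i\in M$. Then $yz(yn_1)+\sum_{i\geqslant2}x_i(m_i+yn_i)=0$, so all the $m_i$ lie in $(y,x')M$. Next, if $ym=yzn_1+\sum_{i\geqslant2}x_in_i$, then $m-zn_1\in(yz,x')M$ by the same multiplication by $z$, hence $m\in(z,x')M$. This proves the claim.

For $2j\leqslant p^N$ the sequence $(t_1^j,\dots,t_q^j)$ is independent. Indeed, we may assume that $M=\Lambda$. A relation then lifts to $\sum t_i^j(m_i-t_i^{p^N-j}n_i)=0$ in the polynomial ring, in which the $t_i^j$ form a regular sequence, and it follows that $m_i\in(t_1^j,\dots,t_q^j)$. By the claim, any sequence whose $i$-th term divides $t_i^j$ is independent. Both assertions now follow by applying \eqref{eq:lech} to one index at a time.
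\end{proof}

\section{Dihedral representations and auxiliary primes}\label{sec:galois}

We attach to $\psi$ a two-dimensional representation with small ramification, and we choose the auxiliary primes. We will use that
\begin{equation}\label{eq:square}
\psi(\tau^2)=1\quad\text{for all }\tau\in\rG_\Q\setminus\rG_K.
\end{equation}
If $K$ is imaginary, write $\tau=gc$ with $c$ a complex conjugation; then $\psi(\tau^2)=\psi(g)\psi^c(g)=1$. If $p=2$, then $\psi$ has odd order and $\psi(\tau^2)=\psi^c(\tau^2)=\psi(\tau^2)^{-1}$.

\subsection{The residual representation}\label{sec:residual}
Let $\tilde\psi$ be the Teichm\"uller lift of $\psi$ and fix $\tau\notin\rG_K$. By \eqref{eq:square} there is a homomorphism $\rG_\Q\to\PGL_2(\overline{\Q}_p)$ sending $g\in\rG_K$ to $\diag(\tilde\psi(g),1)$ and $\tau$ to $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. It is unramified outside $n_\psi$, and it is tame except at $2$ when $2$ ramifies in $K$. In that case the residue field of $K$ above $2$ is $\F_2$, so $\tilde\psi$ is locally unramified, hence of order at most $2$. The local image then has order at most $4$, which leaves finitely many possibilities for the local projective representation.

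Unramified (resp.~tame) local projective representations have unramified (resp.~tame) lifts. By a theorem of Tate, any family of local lifts, almost all unramified, agrees on the inertia groups with a global lift \cite[\S6]{Ser77}. We thus obtain a representation with finite image
\[
\rho_0=\Ind_K^\Q\tilde\phi,\qquad\tilde\phi/\tilde\phi^c=\tilde\psi,
\]
which is unramified outside $n_\psi$ and tame at all odd primes, and whose conductor exponent at $2$ is bounded by an absolute constant.

\subsection{Inert Taylor--Wiles primes}\label{sec:primes}
Set $\eta=\psi^{-1}\chi_p$, and let $\cX\subset\rH^1(\rG_{K,S},\eta)$ be the space of classes which are trivial at all places above $S$ and $\infty$. We put
\[
m=\dim\rH^1(\rG_{K,S},\psi),\qquad q=\dim\cX.
\]
By Poitou--Tate duality, $\cX$ is dual to the space of everywhere locally trivial classes in $\rH^2(\rG_{K,S},\psi)$. Each local $\rH^2$ has dimension at most $1$, and the global Euler characteristic formula gives $\dim\rH^2(\rG_{K,S},\psi)=m-1$ if $K$ is imaginary and $m$ if $K$ is real and $p=2$ (see \cite[Chap.~VIII]{NSW}). In both cases
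\begin{equation}\label{eq:qm}
q\geqslant m-2\#S-2.
\end{equation}

\begin{prop}\label{prop:primes}
For every $N\geqslant1$ there is a set $Q$ of $q$ primes $v\notin S$, inert in $K$ and congruent to $1$ modulo $p^{N+1}$, with the following properties.
\begin{enumerate}
\item Every cocycle in $\rZ^1(\rG_{K,S\cup Q},\psi^{\pm1})$ vanishes on the inertia groups above $Q$.
\item If $p=2$, then the space $\rZ^{\pm}$ of cocycles in $\rZ^1(\rG_{K,S},\psi^{\pm1})$ vanishing at $\Frob_v^2$ for all $v\in Q$ has dimension $m-q+1$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $E$ be the extension of $K(\zeta_{p^{N+1}})$ cut out by $\psi$. It is Galois over $\Q$ and abelian over $K$. As $\eta\neq\eta^c$, the character $\eta$ is non-trivial, so $\rH^1(\Gal(E/K),\eta)=0$ and $\cX$ embeds in $\Hom(\rG_E,k)$.

Since $p$ is admissible, there exist elements $\tau\notin\rG_K$ fixing $\zeta_{p^{N+1}}$, and $\tau^2\in\rG_E$ by \eqref{eq:square}. We claim that the linear forms $x\mapsto x(\tau^2)$ span the dual of $\cX$. If they all vanish at $x$, then comparing $\tau$ with $h\tau$ gives
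\[
x(h)+x(\tau h\tau^{-1})=0\quad\text{for all }h\in\rG_E.
\]
Under conjugation of $h$ by $\rG_K$, the first term transforms by $\eta$ and the second by $\eta^c$. Hence both vanish and $x=0$. By the Chebotarev density theorem we can therefore choose $Q$ as in the statement such that
\begin{equation}\label{eq:loc}
\cX\xrightarrow{\ \sim\ }\bigoplus_{v\in Q}\rH^1_{\mathrm{ur}}(K_v,\eta).
\end{equation}

For $z\in\rH^1(\rG_{K,S\cup Q},\psi)$ and $x\in\cX$, global reciprocity gives $\sum_{v\in Q}\mathrm{inv}_v(z\cup x)=0$. By \eqref{eq:loc} and local duality, $z$ is unramified at $Q$. Since $\psi$ is unramified at $Q$, this proves (i) for $\psi$, and the case of $\psi^{-1}=\psi^c$ follows by conjugation.

If $p=2$, then $\eta=\psi^{-1}$. By \eqref{eq:loc} and conjugation, $\rH^1(\rG_{K,S},\psi^{\pm1})$ surjects onto $\bigoplus_{v\in Q}\rH^1_{\mathrm{ur}}(K_v,k)$. As the coboundaries form a line, we obtain (ii).
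\end{proof}

\section{Katz modular forms at auxiliary level}\label{sec:forms}

In this section we realize a dihedral representation attached to $\psi$ in a space of modular forms of small dimension, and we study the corresponding Hecke algebra at the primes of $Q$.

\subsection{Modular forms with coefficients}\label{sec:coeff}
Let $U\subset\GL_2(\widehat{\Z}^{p})$ be the principal congruence subgroup of level $3$ if $p=2$, and of level $4$ otherwise. For an open subgroup $U'\subset U$, let $X_{U'}$ be the compactified modular curve over $k$, and $\omega$ its Hodge bundle \cite{Katz}. The curve $X_U$ has two components, on each of which $\omega$ has degree at most $2$. We let $X^{\mathrm{ss}}_{U'}$ be the supersingular locus, that is, the divisor of the Hasse invariant, and we set
\[
\bM_w=\varinjlim_{U'}\rH^0(X_{U'},\omega^w),\qquad\bM^{\mathrm{ss}}_w=\varinjlim_{U'}\rH^0(X^{\mathrm{ss}}_{U'},\omega^w).
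\]
These are smooth representations of $\GL_2(\A_f^p)$. Let $T_\ell$ and $Z_\ell$ be the double coset operators of $\diag(\ell,1)$ and $\diag(\ell,\ell)$ in $\GL_2(\Q_\ell)$. We normalize the action so that $X^2-T_\ell X+\ell Z_\ell$ is the classical Hecke polynomial. Multiplication by the Hasse invariant is then equivariant, and there is an equivariant isomorphism $\bM^{\mathrm{ss}}_w\simeq\bM^{\mathrm{ss}}_{w+p^2-1}$ (see \cite{Ser96}).

Let $V$ be a finite-dimensional smooth $k$-representation of $U$ which factors through its components at the primes of $S$. For a smooth representation $\Pi$ we write $\Pi(U')=(\Pi\otimes V)^{U'}$. Let $U''$ be the kernel of $V$ in $U'$. The covering $f:X_{U''}\to X_{U'}$ is \'etale away from the cusps and tame at the cusps. Thus $\cV=(f_*\cO_{X_{U''}}\otimes V)^{U'}$ is a vector bundle of rank $\dim V$, and $\bM_w(U')=\rH^0(X_{U'},\omega^w\otimes\cV)$.

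\begin{lemma}\label{lem:dim}
One has $\rH^1(X_{U'},\omega^w\otimes\cV)=0$ for $w\geqslant3$. For $w\geqslant1$ and $i=0,1$, one has $\dim\rH^i(X_U,\omega^w\otimes\cV)\leqslant48\,w\dim V$.
\end{lemma}

\begin{proof}
If a line bundle $\mathcal L$ has negative degree on each component, then $\rH^0(\mathcal L\otimes\cV)\subset\rH^0(f^*\mathcal L)\otimes V=0$. At a cusp of ramification index $e$, with local parameter $z$ on $X_{U''}$, the bundle $\cV$ has a basis $z^{a_i}x_i$, where $0\leqslant a_i<e$ and $(x_i)$ is a basis of $V$. Hence $\cV^\vee\subset\cV'(\mathrm{cusps})$, where $\cV'$ is the bundle attached to $V^\vee$. By Serre duality and the isomorphism $\Omega^1(\mathrm{cusps})\simeq\omega^2$, the dual of $\rH^1(\omega^w\otimes\cV)$ embeds in $\rH^0(\omega^{2-w}\otimes\cV')$, which vanishes for $w\geqslant3$.

Let $Y$ be an effective divisor on $X_U$ of degree $2w+1$ on each component. Then $\rH^0(\omega^w(-Y)\otimes\cV)=0$, whence $\dim\rH^0(\omega^w\otimes\cV)\leqslant\deg Y\cdot\dim V$. Finally, multiplication by the discriminant embeds $\omega^w\otimes\cV$ in $\omega^{w+12}\otimes\cV$ with cokernel of length at most $48\dim V$, which bounds $\rH^1$.
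\end{proof}

We only use weights $w\geqslant3$ and, when $p$ is odd, the weight $w=1$. Set
\[
(F^0,F^1)=\begin{cases}(\bM_w,0)&\text{if }w\geqslant3,\\(\bM_p,\bM_p^{\mathrm{ss}})&\text{if }w=1,\end{cases}
\]
and let $\cH^0(U')$ and $\cH^1(U')$ be the kernel and the cokernel of the natural map $F^0(U')\to F^1(U')$. By Lemma~\ref{lem:dim} and the exact sequence given by the Hasse invariant, $\cH^i(U')\simeq\rH^i(X_{U'},\omega^w\otimes\cV)$.

Forms of weight at least $3$ lift to characteristic zero, and restriction to the supersingular locus is surjective in weight $p+p^2-1$. Consequently:
\begin{enumerate}[label=\textbf{(L)}]
\item\label{L} As a module over the Hecke operators at the primes outside $S$, the space $F^i(U')$ is a subquotient of a finite sum of lattices of classical modular forms of level $U''$ and weight at least $3$.
\end{enumerate}
In particular, every eigensystem in $F^i(U')$ comes from a semisimple Galois representation. The generalized eigenspaces are therefore unchanged if one omits finitely many of the $T_\ell$ and $Z_\ell$.

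\subsection{Modular data}

\begin{defn}\label{def:datum}
A \emph{modular datum} for $\psi$ consists of a pair $(w,V)$ as above and a representation $\bar\rho=\Ind_K^\Q\phi:\rG_{\Q,S}\to\GL_2(k)$ with $\phi/\phi^c=\psi$, such that $\cH^0(U)_\gm\neq0$. Here $\gm$ is the maximal ideal of $k[T_\ell,Z_\ell:\ell\notin S]$ attached to $\bar\rho$. Its \emph{multiplicity} is
\[
\mu=\max\big(\dim\cH^0(U)_\gm,\ \dim\cH^1(U)_\gm\big).
\]
\end{defn}

We always write $\bar\rho$ in a basis in which it equals $\diag(\phi,\phi^c)$ on $\rG_K$ and is antidiagonal elsewhere. It is irreducible since $\psi\neq1$.

\begin{prop}\label{prop:datum}
There exists a modular datum for $\psi$ with $\mu\leqslant C_0\prod_{\ell\mid n_\psi}(\ell+1)$, where $C_0$ is an absolute constant.
\end{prop}

\begin{proof}
Let $\bar\rho$ be the reduction of the representation $\rho_0$ of \S\ref{sec:residual}. If $p\nmid2n_\psi$, then $K$ is imaginary, and we let $f$ be the weight one theta series attached to $\rho_0$.

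Suppose that $p\mid2n_\psi$. As $K$ is imaginary or $p=2$, the representation $\bar\rho$ is odd. By Serre's conjecture \cite{Ser87}, proved in \cite{KW,Kis}, some twist of $\bar\rho$ by a power of $\chi_p$ arises from a newform $f$ of weight between $2$ and $p+2$, whose level is the prime-to-$p$ conductor of $\bar\rho$. We replace $\bar\rho$ by this twist.

In both cases the level of $f$ is prime to $p$ and divides the conductor of $\rho_0$. At an odd prime $\ell\neq p$ the $p$-adic representation of $f$ is tame, because its reduction is. The local component of $f$ at $\ell$ thus has depth zero, i.e., it has a vector fixed by the principal congruence subgroup of level $\ell$. The representation generated by $f$ therefore contains an irreducible representation $R$ of $\GL_2(\Z/n'\Z)$, where $n'$ is prime to $p$ and is the product of a bounded power of $2$ and of the odd primes $\ell\neq p$ dividing $n_\psi$. Irreducible representations of $\GL_2(\F_\ell)$ have dimension at most $\ell+1$, so
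\[
\dim R\ll\prod_{\ell\mid n_\psi,\ \ell\neq p}(\ell+1).
\]
Intersect $R$ with the lattice of $p$-integral forms and reduce. If $f$ has weight $2$, multiply also by the Hasse invariant. We obtain a $U$-stable subspace $\overline R\subset\bM_w$ of the same dimension as $R$ and killed by $\gm$, where $w=1$ if $p\nmid2n_\psi$, and $3\leqslant w\leqslant p+2$ otherwise. For $V=\overline R^\vee$, the inclusion of $\overline R$ is a non-zero element of $\bM_w(U)$ killed by $\gm$. The bound on $\mu$ follows from Lemma~\ref{lem:dim}.
\end{proof}

\subsection{The Hecke algebra}\label{sec:hecke}
Fix a modular datum, an integer $N\geqslant1$ and a set $Q$ as in Proposition~\ref{prop:primes}. For $v\in Q$ let $\Delta_v$ be the quotient of $\F_v^\times$ of order $p^N$, and set $\Delta=\prod_{v\in Q}\Delta_v$. Let $U_0\subset U$ be the subgroup of matrices which are upper triangular modulo every $v\in Q$, and let $U_1$ be the kernel of the map $U_0\to\Delta$ given by the lower right entries.

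\begin{lemma}\label{lem:free}
The $k[\Delta]$-module $F^i(U_1)$ is free. Its invariants are $F^i(U_0)$, and the norm identifies its coinvariants with $F^i(U_0)$.
\end{lemma}

\begin{proof}
The map $f:X_{U_1}\to X_{U_0}$ is an \'etale $\Delta$-torsor, also at the cusps, where inertia is generated by unipotent matrices. As $\Delta$ is a $p$-group, $f_*\cO_{X_{U_1}}$ is a successive extension of $\#\Delta$ copies of $\cO_{X_{U_0}}$. Hence $\dim F^i(U_1)=\#\Delta\cdot\dim F^i(U_0)$, where for $i=0$ we use the vanishing in Lemma~\ref{lem:dim}. Since $F^i(U_0)$ is the socle of $F^i(U_1)$, the latter equals its injective hull and so is free.
\end{proof}

For $v\in Q$ let $u_v$ be the double coset operator of $\diag(v,1)\in\GL_2(\Q_v)$. Let $A_Q$ be the commutative $k$-algebra of endomorphisms of $F^0(U_1)_\gm\oplus F^1(U_1)_\gm$ generated by $\Delta$, the $u_v$, and the $T_\ell$ and $Z_\ell$ for $\ell\notin S\cup Q$. By \ref{L} it is a quotient of the analogous Hecke algebra in characteristic zero. As $\bar\rho$ is irreducible, Carayol's theorem \cite{Car94} provides a lift of $\bar\rho$
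\[
\rho=(\rho_{ij}):\rG_{\Q,S\cup Q}\to\GL_2(A_Q)
\]
such that $\rho(\Frob_\ell)$ has characteristic polynomial $X^2-T_\ell X+\ell Z_\ell$. In a decomposition group at $v\in Q$, choose a Frobenius element $\Frob_v$ and a lift $\sigma_v$ of a generator of the tame inertia group. We set
\[
\Phi_v=\rho(\Frob_v),\quad\Sigma_v=\rho(\sigma_v),\quad t_v=\det\Sigma_v-1,\quad u_v'=\tr\Phi_v-u_v,\quad\delta_v=u_v'-u_v.
\]

Recall the local-global compatibility at $v$ (\cite{Car86}, see also \cite[Thm.~3.1]{DDT}). A cuspidal representation contributing to the Hecke algebra is either unramified at $v$, or of conductor $v$. In the first case its Galois representation is unramified and $u_v$ satisfies the Hecke polynomial. In the second case its Galois representation is tame and has an unramified quotient of rank one on which $\Frob_v$ acts by $u_v$. In both cases the determinant is given by the central character. It follows that $\rho$ is tame at $v$, that $1+t_v$ is the image of a generator of $\Delta_v$, that $\det\Phi_v$ acts as $vZ_v$ in level $U_0$, and that
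\begin{equation}\label{eq:local}
u_vu_v'=\det\Phi_v,\qquad\tr\Sigma_v=2+t_v,\qquad(\Phi_v-u_v')(\Sigma_v-1)=0.
\end{equation}
Indeed, these identities hold in the characteristic zero Hecke algebra after inverting $p$, and that algebra is torsion-free. We use the $t_v$ to identify $k[\Delta]$ with the ring $\Lambda$ of \S\ref{sec:algebra}.

\begin{prop}\label{prop:factor}
For each $v\in Q$ there exists $b_v\in A_Q$ such that
\[
\Sigma_v=1+b_v(\Phi_v-u_v)\quad\text{and}\quad t_v=b_v\delta_v.
\]
Moreover $b_v$ is a unit multiple of $\rho_{12}(\sigma_v)$.
\end{prop}

\begin{proof}
We drop the index $v$. By \eqref{eq:local} and the Cayley--Hamilton theorem, $(\Sigma-1)^2=t(\Sigma-1)$. As $t^{p^N}=0$, we get $\Sigma^{p^{N+1}}-1=t^{p^{N+1}-1}(\Sigma-1)=0$. Thus $\Phi\Sigma\Phi^{-1}=\Sigma^v=\Sigma$.

Since $v$ is inert in $K$, the off-diagonal entries of $\Phi$ are units, so the centralizer of $\Phi$ is $A_Q[\Phi]$. Write $\Sigma=a+b\Phi$. As $(\Phi-u')(\Phi-u)=0$, the last identity of \eqref{eq:local} becomes $(a-1+bu)(\Phi-u')=0$. Hence $a=1-bu$, which is the first formula. The other two assertions follow by taking the trace and the upper right entry.
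\end{proof}

\subsection{Old forms}
The following proposition makes no assumption on the eigenvalues of $\bar\rho(\Frob_v)$. Let $\varpi_v$ be the automorphism of $\cH^i(U_0)_\gm$ induced by $\left(\begin{smallmatrix}0&1\\v&0\end{smallmatrix}\right)\in\GL_2(\Q_v)$, and set $\delta=\prod_{v\in Q}\delta_v$.

\begin{prop}\label{prop:old}
On $\cH^i(U_0)_\gm$ one has $\varpi_vu_v\varpi_v^{-1}=u_v'$. Moreover $\dim\big(\delta\cdot\cH^i(U_0)_\gm\big)\leqslant2^q\mu$.
\end{prop}

\begin{proof}
The Iwahori--Hecke algebra at $v$ acts on $\cH^i(U_0)_\gm$. Let $s_v$ be the double coset operator of $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. As $v=1$ in $k$, the standard relations read
\[
s_v^2=(v-1)s_v+v=1,\qquad\varpi_v^2=Z_v,\qquad u_v=s_v\varpi_v.
\]
Since $u_vu_v'=Z_v$, we get $u_v'=\varpi_vs_v$, which proves the first assertion. The operator $e_v=1+s_v$ is the trace from the Iwahori subgroup to $\GL_2(\Z_v)$, and
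\[
\delta_v=\varpi_ve_v-e_v\varpi_v.
\]
Operators at distinct primes commute, and $e_Q=\prod_{v\in Q}e_v$ factors through $\cH^i(U)_\gm$. Expanding the product $\delta$, we see that its image lies in the sum of the $2^q$ subspaces $\big(\prod_{v\in Q'}\varpi_v\big)e_Q\cH^i(U_0)_\gm$ with $Q'\subset Q$. Each of them has dimension at most $\mu$.
\end{proof}

\section{Multiplicities of dihedral eigensystems}\label{sec:mult}

The goal of this section is the following lower bound, from which Theorem~\ref{thm:B} will follow at once.

\begin{thm}\label{thm:mult}
For every modular datum for $\psi$ and every integer $\lambda\geqslant1$, one has
\[
\mu\geqslant\Big(\frac{\kappa_p\lambda}{1+\lambda}\Big)^{q}(6\lambda)^{-20\#S}.
\]
\end{thm}

We keep the notation of \S\ref{sec:hecke}. The set $Q$ depends on $N$, whereas $q$ and $\mu$ do not.

\subsection{Odd characteristic}
Assume that $p$ is odd. As $\mu\geqslant1$, we may suppose that $q\geqslant2$. The matrix $\bar\rho(\Frob_v)$ has trace zero, so its eigenvalues $\pm\alpha_v$ are distinct and $\delta$ is a unit in $A_Q$. By Proposition~\ref{prop:old}, the space $\cH^i(U_0)_\gm$ has dimension at most $2^q\mu$, and the $\varpi_v$ permute transitively its $2^q$ generalized eigenspaces for $(u_v)_{v\in Q}$. Each of these thus has dimension at most $\mu$. For $i=0$ they are non-zero, because $\cH^0(U_0)_\gm\supset\cH^0(U)_\gm$.

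Let $(A,\gn)$ be the local factor of $A_Q$ in which $u_v\equiv\alpha_v$ for all $v$, and let $P^i$ be the corresponding summand of $F^i(U_1)$. It is free over $\Lambda$ by Lemma~\ref{lem:free}. Define the $A$-module
\[
M=\begin{cases}\mathrm{coker}\big((P^1)^\vee\to(P^0)^\vee\big)&\text{if }\dim P^0\geqslant\dim P^1,\\ \mathrm{coker}\big(P^0\to P^1\big)&\text{otherwise.}\end{cases}
\]
In the first case $M/\gt M$ is dual to the $A$-part of $\cH^0(U_0)$, and in the second case it is the $A$-part of $\cH^1(U_0)$. In both cases $M\neq0$ and $\dim M/\gt M\leqslant\mu$. The dual of a free $\Lambda$-module being free, Lemma~\ref{lem:balanced} applies to $M$ and gives $\dim M/\gt^JM\geqslant J^{q-1}/(q-1)!$ for $J=p^N$.

The map $g\mapsto\rho_{12}(g)/\phi^c(g)$ is a cocycle on $\rG_{K,S\cup Q}$ with values in $(\gn/\gn^2)\otimes\psi$. By Proposition~\ref{prop:primes}(i) it vanishes at $\sigma_v$, so $t_v\in\gn^2$ by Proposition~\ref{prop:factor}. Letting $N$ vary, we can apply Lemma~\ref{lem:hilbert} with $\gb=\gt A$, $e=2$ and $d=q-1$. It yields $\mu\geqslant(2\lambda)^{q-1}(1+\lambda)^{-q}$, proving Theorem~\ref{thm:mult} for $p$ odd.

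\subsection{Characteristic two}
Assume that $p=2$. Then $\bar\rho(\Frob_v)$ has a double eigenvalue $\alpha_v$, and $A_Q$ is local. Let $\gb\subset A_Q$ be the ideal generated by the $b_v$. By class field theory and genus theory, $r=\dim\Hom(\rG_{K,S},k)$ is at most $3\#S+1$. In view of \eqref{eq:qm}, the integer
\[
s=2r+1+2(m-q+1),
\]
which does not depend on $N$, satisfies $s\leqslant10\#S+9\leqslant20\#S$.

The next proof uses the standard passage from matrix coefficients to characters and cocycles \cite[\S1.5]{BC}, in the case where both off-diagonal coefficients vanish residually (compare \cite[\S4.3]{BDS}). The cube which appears in it is a counterpart of the theorem of Koch and Venkov \cite{KV} on the depth of relations in class field towers of imaginary quadratic fields.

\begin{prop}\label{prop:six}
There is a proper ideal $\gy\subset A_Q$ generated by $s$ elements such that $\gb A\subset\gn^6$, where $\gn$ is the maximal ideal of $A=A_Q/\gy$.
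\end{prop}

\begin{proof}
Choose $g_1,\dots,g_r\in\rG_K$ generating the maximal abelian pro-$2$ quotient of $\rG_{K,S}$, and an element $\tau\notin\rG_K$. By Proposition~\ref{prop:primes}(ii), for each sign we can also choose $m-q+1$ elements $h_j^\pm\in\rG_K$ such that no non-zero cocycle in $\rZ^\pm$ vanishes at all of them. Let $\gy$ be generated by the elements
\[
\rho_{11}(g_i)-\phi(g_i),\quad\rho_{22}(g_i)-\phi^c(g_i),\quad\det\rho(\tau)-\det\bar\rho(\tau),\quad\rho_{12}(h_j^+),\quad\rho_{21}(h_j^-).
\]
From now on we work in $A$. Let $I\subset\gn$ be the ideal generated by $\rho_{12}(g)$ and $\rho_{21}(g)$ for $g\in\rG_K$. We will show that $\gb\subset I^3$ and that $I\subset\gn^2$.

Set $\ga=I^2+\gb$. Modulo $\ga$, the functions $\rho_{11}/\phi$ and $\rho_{22}/\phi^c$ are characters of $\rG_{K,S\cup Q}$ of $2$-power order. They are unramified at $Q$, because $\Sigma_v\equiv1$ modulo $\gb$, and they are trivial on the $g_i$. Hence
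\begin{equation}\label{eq:diag}
\rho_{11}\equiv\phi\quad\text{and}\quad\rho_{22}\equiv\phi^c\pmod{\ga}\quad\text{on }\rG_K.
\end{equation}
The formula $\rho_{12}(gh)=\rho_{11}(g)\rho_{12}(h)+\rho_{12}(g)\rho_{22}(h)$ now shows that $\rho_{12}/\phi^c$ is a cocycle with values in $(I/\ga I)\otimes\psi$. It vanishes at each $\sigma_v$ by Proposition~\ref{prop:primes}(i). Proposition~\ref{prop:factor} then gives $\gb\subset\ga I=I^3+I\gb$, so $\gb\subset I^3$ by Nakayama's lemma.

In particular $\ga\subset\gn^2$. By \eqref{eq:diag} and the choice of $\gy$, we deduce that $\det\rho\equiv\det\bar\rho$ modulo $\gn^2$ on all of $\rG_\Q$, so $\det\Phi_v\equiv\alpha_v^2$. Since $A$ has characteristic $2$ and $u_v-\alpha_v\in\gn$, we also have $u_v^2\equiv\alpha_v^2$ modulo $\gn^2$. Therefore
\[
u_v\tr\Phi_v=u_v^2+\det\Phi_v\in\gn^2,
\]
and $\tr\Phi_v\in\gn^2$. The off-diagonal entries of $\Phi_v^2=(\tr\Phi_v)\Phi_v-\det\Phi_v$ thus lie in $\gn^2$.

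Let $\theta$ be a linear form on $\gn/\gn^2$. The cocycle $\theta(\rho_{12})/\phi^c$ is unramified at $Q$ by Proposition~\ref{prop:primes}(i), and we have just seen that it vanishes at each $\Frob_v^2$. So it belongs to $\rZ^+$, and it is zero since it vanishes at the $h_j^+$. In the same way $\theta(\rho_{21})/\phi\in\rZ^-$ is zero. Hence $I\subset\gn^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mult} for $p=2$]
If $q\leqslant s$, the right hand side of the inequality is at most $1$. Assume that $q>s$. We have $w\geqslant3$, and by Lemma~\ref{lem:free} the module $M=\cH^0(U_1)_\gm$ is non-zero and free over $\Lambda$, with $M/\gt M\simeq\cH^0(U_0)_\gm$. Since $t_v=b_v\delta_v$, Lemma~\ref{lem:lech}(i) identifies $M/\gb M$ with $\delta\cdot(M/\gt M)$. Proposition~\ref{prop:old} now gives
\begin{equation}\label{eq:mazur}
\dim M/\gb M\leqslant2^q\mu.
\end{equation}

Set $j=2^{N-1}$ and $J=qj$. As $\gb^J$ is contained in the ideal generated by the $b_v^j$, Lemma~\ref{lem:lech}(ii) shows that $\dim M/\gb^JM\geqslant(J/q)^q$. By \eqref{eq:mazur}, the $(2^q\mu J)$-th power of each of the $s$ generators of $\gy$ kills $M/\gb^JM$. The $A$-module $\overline M=M/\gy M$ therefore satisfies
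\[
\dim\overline M/\gb\overline M\leqslant2^q\mu,\qquad\dim\overline M/\gb^J\overline M\geqslant\frac{(J/q)^q}{(2^q\mu J)^s}.
\]
Letting $N$ vary and using Proposition~\ref{prop:six}, we apply Lemma~\ref{lem:hilbert} with $e=6$ and $d=q-s$. It yields $2^q\mu\geqslant(6\lambda)^{q-s}(1+\lambda)^{-q}$, as required.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}
Apply Theorem~\ref{thm:mult} to the datum of Proposition~\ref{prop:datum}, for which $\mu\leqslant C_02^{\#S}n_\psi$. We obtain
\[
q\log\frac{\kappa_p\lambda}{1+\lambda}\leqslant\log n_\psi+\log C_0+\big(\log2+20\log(6\lambda)\big)\#S.
\]
It remains to take $\lambda$ large in terms of $\varepsilon$ and to use \eqref{eq:qm}.\qed

\begin{rem}\label{rem:limits}
Both parts of the admissibility condition are needed by the method. If $K\subset\Q(\zeta_{p^\infty})$, then no prime $v\equiv1\pmod{p^{N+1}}$ is inert in $K$ once $N$ is large. If $K$ is real and $p$ is odd, then $\bar\rho$ can be even, in which case it occurs in no space of Katz modular forms.
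\end{rem}

\section{Arithmetic applications}\label{sec:applications}

We now deduce Theorem~\ref{thm:A} and the two applications announced in the introduction.

\subsection{Generators of solvable groups and proof of Theorem~\ref{thm:A}}
The following criterion goes back to Gasch\"utz \cite{Gas}.

\begin{lemma}\label{lem:gaschutz}
Let $G$ be a finite solvable group and let $d\geqslant1$ be an integer. If $\#\rZ^1(G,W)\leqslant(\#W)^d$ for every chief factor $W$ of $G$, then $d(G)\leqslant d$.
\end{lemma}

\begin{proof}
Let $W$ be a minimal normal subgroup. The hypothesis passes to $G/W$, which by induction has $d$ generators. Each of the $(\#W)^d$ lifts of this tuple to $G$ generates either $G$ or a complement of $W$, and a complement contains only one such lift. If there is no complement, we are done. Otherwise the number of complements is $\#\rZ^1(G/W,W)$. This is strictly less than $\#\rZ^1(G,W)$, because the projection of $G=W\rtimes G/W$ onto $W$ is a cocycle. Hence some lift generates $G$.
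\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The group $G=\Gal(L/\Q)$ is solvable. Let $W$ be a chief factor, of characteristic $p$, and let $S$ be the set of primes dividing $6pn$. The number of prime factors of $n$ being $o(\log n)$, we have
\begin{equation}\label{eq:S}
\#S\leqslant\varepsilon'\log n+C_{\varepsilon'}\quad\text{for every }\varepsilon'>0.
\end{equation}
The representation $W\otimes k$ is semisimple, and each of its irreducible constituents $W'$ satisfies
\[
\dim\rZ^1(G,W')\leqslant\dim W'+\dim\rH^1(\rG_{\Q,S},W').
\]
By Lemma~\ref{lem:gaschutz} and \eqref{eq:S}, it suffices to prove that
\begin{equation}\label{eq:goal}
\frac{\dim\rH^1(\rG_{\Q,S},W')}{\dim W'}\leqslant\frac{1+\varepsilon}{\log4}\log n+O_\varepsilon(\#S).
\end{equation}

If $W$ is a chief factor of $\Gal(H/\Q)$, then $W'$ is a character of order at most $2$. Otherwise $p$ divides $[L:H]$, so it is admissible. A nilpotent normal subgroup acts trivially on every chief factor, hence $W'$ is a representation of $\Gal(H/\Q)$. Let $\psi$ be a character of $\Gal(H/K)$ occurring in it. If $\psi^2=1$, then $W'$ is again a character of order at most $2$, by the argument for \eqref{eq:square}. If $\psi^2\neq1$, then $W'=\Ind_K^\Q\psi$ has dimension $2$, and \eqref{eq:goal} follows from Shapiro's lemma and Theorem~\ref{thm:B}.

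It remains to treat characters $\xi$ of order at most $2$. For $\xi=1$ we have $\dim\rH^1(\rG_{\Q,S},k)\leqslant\#S+1$. Otherwise $p$ is odd, $\xi$ cuts out a quadratic field $E$ with $|D_E|\leqslant4n$, and $\rH^1(\rG_{\Q,S},\xi)$ embeds in $\Hom(\rG_{E,S},k)$. By class field theory the latter has dimension at most $\log_3\#\Cl_E+2\#S+2$. Since $\#\Cl_E\ll n^{3/4}$ and $3/(4\log3)<1/\log4$, we obtain \eqref{eq:goal}.
\end{proof}

\subsection{Class field towers}

\begin{cor}\label{cor:tower}
Let $H$ be the Hilbert class field of a quadratic field $K$. Let $L_\infty$ be the compositum of the maximal unramified pro-$p$ extensions of $H$, where $p$ runs over the admissible primes. Then for every $\varepsilon>0$ the group $\Gal(L_\infty/K)$ is topologically generated by at most $(1+\varepsilon)\log_2|D_K|+C_\varepsilon$ elements. In particular, this bound holds for $\Gal(K^{(2)}/K)$ whenever $K$ is imaginary with even class number.
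\end{cor}

\begin{proof}
The field $L_\infty$ is a union of fields $L$ satisfying the hypotheses of Theorem~\ref{thm:A} with $n\leqslant|D_K|$. By Schreier's formula $d(\Gal(L/K))\leqslant2d(\Gal(L/\Q))-1$, and a uniform bound on the number of generators passes to the inverse limit. If $K$ is imaginary with even class number, then at least two primes ramify in $K$ by genus theory. All primes are then admissible, so $K^{(2)}\subset L_\infty$.
\end{proof}

\subsection{The $2$-torsion in class groups}
Theorem~\ref{thm:mult} gives more when many characters share the same space of modular forms.

\begin{cor}\label{cor:torsion}
Let $\ell\equiv3\pmod4$ be a prime and let $H$ be the Hilbert class field of $K=\Q(\sqrt{-\ell})$. As $\ell\to\infty$, one has
\[
\#\Cl_H[2]\leqslant|D_H|^{\frac{\log2}{\log9}+o(1)},\qquad\text{where }\frac{\log2}{\log9}<0.316.
\]
\end{cor}

\begin{proof}
Take $p=2$, $S=\{2,3,\ell\}$, $w=3$ and $V=k[\mathbf P^1(\F_\ell)]$. The class number $h$ of $K$ is odd. Hence each non-trivial character $\psi:\Cl_K\to k^\times$ can be written as $\phi^2=\phi/\phi^c$ for a character $\phi$ of $\Cl_K$. The theta series of the Teichm\"uller lift of $\phi$ has weight one, level $\ell$ and quadratic character, so its reduction has level $\Gamma_0(\ell)$. Multiplying by the square of the Hasse invariant, we see that $(w,V,\Ind_K^\Q\phi)$ is a modular datum for $\psi$.

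The corresponding maximal ideal determines the pair $\{\psi,\psi^{-1}\}$, and $\dim\cH^0(U)\ll\ell$ by Lemma~\ref{lem:dim}. Write $m_\psi=\dim\rH^1(\rG_{K,S},\psi)$. By Theorem~\ref{thm:mult} and \eqref{eq:qm}, for every $1<\kappa<3$ there is a constant $C_\kappa$ such that $\sum_{\psi\neq1}\kappa^{m_\psi}\leqslant C_\kappa\ell$. By convexity, and Siegel's theorem that $h=\ell^{1/2+o(1)}$, we get
\[
\sum_{\psi\neq1}m_\psi\leqslant(h-1)\log_\kappa\frac{C_\kappa\ell}{h-1}\leqslant\Big(\frac12+o(1)\Big)\frac{h\log\ell}{\log\kappa}.
\]
Decompose $\Hom(\Cl_H,k)$ under the group $\Gal(H/K)$, which has odd order. Its invariants are $\Hom(\Cl_K,k)=0$, and by inflation--restriction the other eigenspaces embed in the groups $\rH^1(\rG_{K,S},\psi)$. So the $2$-rank of $\Cl_H$ is at most $\sum_{\psi\neq1}m_\psi$. As $|D_H|=\ell^h$, the corollary follows by letting $\kappa$ tend to $3$.
\end{proof}

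\section*{Glossary of notation}
{\footnotesize
\begin{multicols}{2}
\noindent
$A_Q$ \dotfill Hecke algebra of level $U_1$, \S\ref{sec:hecke}\\
$b_v$ \dotfill ramification parameter, Prop.~\ref{prop:factor}\\
$d(G)$ \dotfill minimal number of generators\\
$F^i$, $\cH^i$ \dotfill spaces of Katz forms, \S\ref{sec:coeff}\\
$m$ \dotfill dimension of $\rH^1(\rG_{K,S},\psi)$, \S\ref{sec:primes}\\
$Q$, $q$ \dotfill auxiliary primes and their number, \S\ref{sec:primes}\\
$t_v$ \dotfill diamond parameter, \S\ref{sec:hecke}\\
$U$, $U_0$, $U_1$ \dotfill levels, \S\ref{sec:coeff}, \S\ref{sec:hecke}\\
$u_v$, $u_v'$ \dotfill Frobenius eigenvalues, \S\ref{sec:hecke}\\
$\delta_v$ \dotfill $u_v'-u_v$\\
$\kappa_p$ \dotfill $2$ for $p$ odd, $3$ for $p=2$\\
$\mu$ \dotfill multiplicity, Def.~\ref{def:datum}
\end{multicols}}

\end{document}
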